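\documentclass[aps,nofootinbib,onecolumn]{revtex4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Unbounded Randomness Expansion With Two Devices Against No-Signalling Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A user who holds a short random seed and some devices built by an adversary can use Bell tests to obtain a longer string that the adversary cannot predict. The string can even be arbitrarily long. However, the known protocols for this pass randomness back and forth among several permanently isolated devices, and their security proofs assume quantum theory. We ask whether either feature is necessary.

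We give a protocol that uses two devices, the fewest possible, and a seed whose length is independent of the output length. It is non-adaptive, needs no privacy amplification, and lets the devices communicate between rounds. The devices may be arbitrary no-signalling systems with memory. The output is composably secure against quantum side information. It is also $\epsilon$-private against a general no-signalling adversary who chooses her measurement knowing the seed and any $\ell$ bits of information about the output, for a seed of $\tilde O((\ell+1)/\epsilon^2)$ bits. Conversely, every two-device protocol in this model needs $\Omega(\ell+1/\epsilon)$ seed bits, and no fixed number of devices removes the dependence on $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

A random number generator is useful in cryptography only if its output is unknown to everyone else, including its manufacturer. Bell tests allow a user, Bob, to check this without opening his devices. The tests themselves consume randomness, so the natural task is \emph{randomness expansion}: turning a short seed into a longer private string.

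The task was introduced by Colbeck and Kent~\cite{Thesis,CK}. They proposed a three-device protocol intended to lengthen the seed by a constant factor, and an iteration intended to give unbounded expansion with a growing number of devices. They left security open, both against a quantum adversary and against one limited only by the no-signalling principle.

The quantum problem has since been studied extensively. Quadratic expansion against classical side information~\cite{Pironio} was followed by exponential expansion against quantum side information~\cite{VV,MS}. Coudron and Yuen~\cite{CY} obtained unbounded expansion with eight devices. Miller and Shi~\cite{MS}, using a lemma of Chung, Shi and Wu~\cite{CSW}, reduced this to four, and blind expansion~\cite{MSblind,GEAT} has been suggested as a route to three. These schemes feed the outputs of some devices into others, so the devices must stay isolated throughout. For broad classes of non-adaptive protocols built from a fixed game, expansion is at most doubly exponential~\cite{CVY}.

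Less is known for no-signalling adversaries. Chained Bell inequalities certify secret bits~\cite{BHK,BKP}, even with two devices that have memory~\cite{BCK}, but these protocols consume more randomness than they produce. Privacy amplification works if each measurement has its own device~\cite{Masanes}, while for reused devices it faces several no-go results~\cite{HRW,AT,SW}. Min-entropy has recently been shown to accumulate for reused devices~\cite{RLW}. We know of no earlier protocol for unbounded expansion against such adversaries with a fixed number of devices, even for an adversary whose measurement is fixed in advance.

Here we give one with two devices (Theorem~\ref{thm:main}). The new idea is the following. A chained Bell test can certify that the output distribution, as seen by the adversary, is nearly invariant under a chosen permutation of the outputs. The length of the chain does not depend on the number of outputs. If the permutations tested form an expander graph, near-invariance implies near-uniformity. Since expanders of constant degree exist in all sizes, a fixed number of settings certifies any number of bits. The bounds of~\cite{CVY} do not apply, because our answers grow while the number of rounds stays fixed.

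Several ingredients come from earlier work. The chain argument is that of~\cite{BKP,CR}, and drawing the output from a randomly chosen round follows~\cite{BHK,BCK}. Quantum expanders were used in~\cite{AHL} to test large entangled states with constant communication and trusted operations. Games with very short questions and long answers appear in~\cite{NZ}, where the analysis relies on quantum rigidity.

We should be clear about the limits of the result. Against quantum side information, our guarantee is the usual composable one. Against post-quantum side information, it allows the adversary's choice of measurement to depend on only $\ell$ bits of information about the output, and the seed grows linearly with $\ell$. We prove that this is unavoidable in our model (Theorem~\ref{thm:limits}). Our seed is also polynomial in $1/\epsilon$, which is again unavoidable here, whereas the quantum-secure protocols of~\cite{CY,MS} need only polylogarithmically many bits. Finally, unlike~\cite{MS}, we do not tolerate a constant level of noise.

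\section{Preliminaries}

\subsection{Assumptions}

Logarithms are to base 2. We call the adversary Eve and assume the following.
\begin{enumerate}
\item Nothing leaves Bob's laboratory unless he publishes it, and his classical processing is trusted.
\item Bob's seed is uniform and independent of the devices and of Eve. (Independence of Eve is dropped in Section~\ref{sec:prot}.)
\item Bob uses the devices in rounds. In each round, every device receives an input and returns an output, both from finite alphabets. The devices cannot signal to one another during a round. They may have memory and may communicate between rounds.
\item Eve's operations on her own system do not signal to the devices.
\end{enumerate}

Eve's system has settings $w$, each with finitely many outcomes $e$. An unnormalized \emph{state} is a table $v(e|w)\geq0$ whose \emph{weight} $|v|=\sum_ev(e|w)$ does not depend on $w$. For any real table we put
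\[
\|v\|=\sup_w\sum_e|v(e|w)|.
\]
If Eve's system is quantum, states are positive operators, settings are POVMs, and this is the trace norm.

A \emph{history} $h$ lists all inputs and outputs so far. An \emph{attack} assigns to each history a state $v_h$, whose weight is the probability of those outputs given those inputs. For two devices $A$ and $B$, with inputs $x,y$ and outputs $a,b$, we require $|v_\emptyset|=1$ and
\begin{equation}\label{eq:ns}
\sum_{a,b}v_{h,xyab}=v_h,\qquad
\sum_bv_{h,xyab}\ \text{is independent of }y,\qquad
\sum_av_{h,xyab}\ \text{is independent of }x.
\end{equation}
For more devices, summing over the latest output of any one device must likewise remove the dependence on its latest input. This is the weak time-ordered no-signalling model of~\cite{BPA}.

We call the devices \emph{isolated} if, in addition, summing over all outputs of one device from some round onwards removes the dependence on its inputs from that round onwards. Isolated devices, and all quantum attacks, are special cases of~\eqref{eq:ns}.

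One device cannot suffice. Its behaviour is a mixture of deterministic ones, and Eve can keep a record of which was chosen.

\subsection{Non-classical correlations}\label{sec:chain}

Let $S=\{0,1\}^N$, let $G$ be a finite indexed family of involutions of $S$ without fixed points, and let $m\geq4$ be even. Our test has one chain~\cite{BC} for each $g\in G$, with settings $(g,0),\ldots,(g,m)$. Even positions belong to $A$ and odd positions to $B$. All the end settings $(g,0)$ and $(g,m)$ are \emph{the same} input to $A$, which we write as $*$.

To test the \emph{link} $(g,j)$, where $0\leq j<m$, Bob gives the settings $(g,j)$ and $(g,j+1)$ to their respective devices. Let $s,s'\in S$ be the corresponding outputs. The test is passed if
\[
s'=s\quad\text{for }j<m-1,\qquad\qquad s'=g(s)\quad\text{for }j=m-1.
\]

Quantum devices can almost always pass. Let them share $2^{-N/2}\sum_s\ket{s}\ket{s}$. The operator $U_g\ket{s}=\ket{g(s)}$ is Hermitian and unitary, so the vectors
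\[
\ket{s;g,j}=\exp(i\theta_jU_g)\ket{s}=\cos\theta_j\ket{s}+i\sin\theta_j\ket{g(s)},
\qquad\theta_j=\frac{\pi j}{2m},
\]
form an orthonormal basis. On input $(g,j)$ with $0<j<m$, device $A$ measures in this basis and device $B$ in its complex conjugate. On input $*$, device $A$ measures in the computational basis. This serves both ends of every chain, since $\ket{s;g,0}=\ket{s}$ and $\ket{s;g,m}=i\ket{g(s)}$. Consecutive vectors with the same label have overlap $\cos(\pi/2m)$. Each test therefore fails with probability
\begin{equation}\label{eq:honest}
\sin^2(\pi/2m)<2.5/m^2.
\end{equation}

To describe what the test certifies, define for any family of states $(v_s)_{s\in S}$
\[
\nabla v=\E_{g\in G}\sum_s\|v_s-v_{g(s)}\|.
\]

\begin{lemma}\label{lem:chain}
Fix an attack and a history $h$. Let $v_s$ be Eve's state when $A$ next receives $*$ and outputs $s$. Let $q_h$ be the total weight of the failing outputs when a link is tested instead, averaged uniformly over links. Then $\nabla v\leq2mq_h$.
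\end{lemma}

\begin{proof}
Fix $g$. Let $v^j_s$ be Eve's state when the setting $(g,j)$ yields $s$, summed over the other device's output. By~\eqref{eq:ns}, this does not depend on the other device's input, and $v^0_s=v^m_s=v_s$.

Let $v_{ss'}$ be the joint states for the link $(g,j)$, and $q_{g,j}$ its failing weight. For $j<m-1$,
\[
v^j_s-v^{j+1}_s=\sum_{s'\neq s}v_{ss'}-\sum_{s'\neq s}v_{s's}.
\]
The norm of a state is its weight, so $\sum_s\|v^j_s-v^{j+1}_s\|\leq2q_{g,j}$. In the same way, $\sum_s\|v^{m-1}_s-v^m_{g(s)}\|\leq2q_{g,m-1}$. Add these $m$ inequalities and average over $g$.
\end{proof}

\section{Private Randomness Expansion}

\subsection{Security Definitions}

A protocol either aborts or outputs a string $s\in S$. Afterwards Bob publishes some data $u$, which always includes the seed and whether he aborted. For non-aborting $u$, let $v_{u,s}$ be Eve's state, weighted by the joint probability of $u$ and $s$. In the ideal situation $s$ is replaced by an independent uniform string, so that $v_{u,s}$ becomes $\bar v_u=2^{-N}\sum_sv_{u,s}$.

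\begin{definition}
The \emph{error with $\ell$ bits of leakage} is
\begin{equation}\label{eq:def}
\Delta_\ell=\frac12\sum_{u\ \text{non-aborting}}\ \sup_{|M|\leq2^\ell}\ \sum_s\max_{w\in M}\sum_e\bigl|v_{u,s}(e|w)-\bar v_u(e|w)\bigr|,
\end{equation}
where $M$ ranges over sets of Eve's settings.
\end{definition}

This is Eve's best advantage in telling the real situation from the ideal one in the following experiment. She learns $u$, and then any $\ell$-bit function of $s$ that she chooses. She next measures her system. Finally she is shown \emph{all} of $s$ and makes her guess.

The error is non-decreasing in $\ell$ and in the amount published. The case $\ell=0$ already covers arbitrary classical side information, and any measurement chosen after the seed is revealed. At the other extreme,
\[
\Delta_N=\frac12\sum_{u,s}\|v_{u,s}-\bar v_u\|
\]
is the composable criterion. For quantum side information it is the trace distance from the ideal, weighted by the probability of not aborting. For no-signalling side information it is the criterion of~\cite{Masanes}. Delaying a measurement until part of a key is known can help an adversary, an effect known as locking~\cite{KRBM}.

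\subsection{Privacy Without Amplification}\label{sec:exp}

We take $N=2n+1$. Even lengths are obtained by discarding a bit, which cannot increase~\eqref{eq:def}. Consider the eight permutations of $\mathbb{Z}_{2^n}^2$ that send $(p_1,p_2)$ to
\[
(p_1\pm2p_2,\,p_2),\quad(p_1\pm(2p_2+1),\,p_2),\quad(p_1,\,p_2\pm2p_1),\quad(p_1,\,p_2\pm(2p_1+1)).
\]
These define the Margulis--Gabber--Galil expander. The operator $K$ that averages a function over them is symmetric. On functions of mean zero its norm is at most $5\sqrt2/8$, for every $n$~\cite[Theorem~8.2]{HLW}.

Identify $S$ with $\{0,1\}\times\mathbb{Z}_{2^n}^2$. For each of the $8^t$ words $\gamma$ of length $t$ in these permutations, define
\[
g_\gamma(0,p)=(1,\gamma p),\qquad g_\gamma(1,p)=(0,\gamma^{-1}p).
\]
These involutions form our family $G$. The honest measurements need only $O(tN)$ gates: apply $\gamma^{-1}$ controlled on the first qubit, rotate that qubit, and measure in the computational basis.

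The averaging operator $(\cA f)(s)=\E_gf(g(s))$ is the tensor product of a bit flip with $K^t$. It has eigenvalue $1$ on the constants and $-1$ on the sign of the first bit. All its other eigenvalues have modulus at most
\[
\lambda=(5\sqrt2/8)^t\leq2^{-t/6}.
\]

\begin{lemma}\label{lem:exp}
Suppose $\lambda\leq\frac12$. Let $(v_s)$ be states with total weight $\nu$ and mean $\bar v$.

(a) For every set $M$ of at most $2^\ell$ settings,
\[
\frac12\sum_s\max_{w\in M}\sum_e|v_s(e|w)-\bar v(e|w)|\leq\frac52\nabla v+\frac12\,2^{\ell/2}\lambda\nu.
\]

(b) If the states are quantum, then $\frac12\sum_s\|v_s-\bar v\|\leq\sqrt{2\nu\nabla v}$.
\end{lemma}

\begin{proof}
For a function $f$ from $S$ to a Hilbert space, with mean $\bar f$,
\[
\E_g\sum_s\|f(s)-f(g(s))\|_2^2=2\langle f,(1-\cA)f\rangle\geq2(1-\lambda)\sum_s\|f(s)-\bar f\|_2^2.
\]
Hence
\begin{equation}\label{eq:p2}
2^{-N}\sum_{s,s'}\|f(s)-f(s')\|_2^2\leq2\,\E_g\sum_s\|f(s)-f(g(s))\|_2^2.
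\end{equation}
For real $f$, apply this to the indicator of $\{f>\tau\}$ and integrate over $\tau$. This gives the Cheeger inequality
\begin{equation}\label{eq:p1}
\sum_s|f(s)-\bar f|\leq2^{-N}\sum_{s,s'}|f(s)-f(s')|\leq2\,\E_g\sum_s|f(s)-f(g(s))|.
\end{equation}

(a) Put $d_w(s)=\sum_e\bigl(\bar v(e|w)-v_s(e|w)\bigr)^+$, where $z^+=\max(z,0)$. Since
\[
\sum_e|v_s(e|w)-\bar v(e|w)|=2d_w(s)+|v_s|-|\bar v|,
\]
the quantity to be bounded equals $\sum_s\max_{w\in M}d_w(s)$. We have
\[
0\leq d_w\leq2^{-N}\nu,\qquad|d_w(s)-d_w(s')|\leq\|v_s-v_{s'}\|,\qquad\sum_sd_w(s)\leq\nabla v.
\]
The last bound follows by applying~\eqref{eq:p1} to $s\mapsto v_s(e|w)$ and summing over $e$.

The operator $\cB=(\cA+\cA^2)/2$ has norm at most $\lambda$ on functions of mean zero. Write
\[
d_w=(d_w-\cB d_w)+\bar d_w+\cB(d_w-\bar d_w).
\]
We maximize each term over $w$ and sum over $s$.

The first term is at most
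\[
\tfrac12\E_g\|v_s-v_{g(s)}\|+\tfrac12\E_{g,g'}\|v_s-v_{g'(g(s))}\|
\]
for every $w$. As each $g$ is a bijection, it contributes at most $\frac32\nabla v$. The second term contributes at most $\nabla v$.

For the third, note that $d_w$ has variance at most $(2^{-N}\nu/2)^2$. Bound the maximum over $w$ by the root of the sum of squares, and use Cauchy--Schwarz in $s$. The contribution is at most
\[
2^{N/2}\Bigl(\sum_{w\in M}\sum_s|\cB(d_w-\bar d_w)(s)|^2\Bigr)^{1/2}
\leq2^{N/2}\Bigl(2^\ell\lambda^22^N(2^{-N}\nu/2)^2\Bigr)^{1/2}=\tfrac12\,2^{\ell/2}\lambda\nu.
\]

(b) Positive trace-class operators satisfy
\[
\|\sqrt\rho-\sqrt\sigma\|_2^2\leq\|\rho-\sigma\|\leq\|\sqrt\rho-\sqrt\sigma\|_2\,\|\sqrt\rho+\sqrt\sigma\|_2,
\]
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The left inequality is due to Powers and St{\o}rmer~\cite{PS}. The right one is Cauchy--Schwarz, since $\rho-\sigma$ is half the anticommutator of $\sqrt\rho-\sqrt\sigma$ and $\sqrt\rho+\sqrt\sigma$.

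Apply~\eqref{eq:p2} to $f(s)=\sqrt{v_s}$, and use $\|f(s)+f(s')\|_2^2\leq2|v_s|+2|v_{s'}|$. A further use of Cauchy--Schwarz gives
\[
\sum_s\|v_s-\bar v\|\leq2^{-N}\sum_{s,s'}\|v_s-v_{s'}\|\leq(2\nabla v)^{1/2}(4\nu)^{1/2}.\qedhere
\]
\end{proof}

\section{The Protocol}\label{sec:prot}

Neither lemma involves $N$ in its bound. It remains for Bob to find a round in which the devices would almost certainly have passed a test.

\subsection*{Protocol 1}

The parameters are the output length $N$, an integer $\ell\geq0$, and $0<\epsilon\leq\frac12$. Let $m$ and $F$ be the least powers of two with $m\geq80/\epsilon$ and $F\geq3\log(1/\epsilon)$. Put
\[
T=Fm^2/8,\qquad t=6\lceil\ell/2+\log(1/\epsilon)\rceil,
\]
and let $G$ be the family of Section~\ref{sec:exp}.

\begin{enumerate}
\item Bob reads from his seed a uniform number $I\in\{1,\ldots,T\}$ and $T-1$ independent uniform links.
\item In rounds $1,\ldots,I-1$ he tests the first $I-1$ links, giving each device only its own current setting.
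\item If at least $F$ of these tests fail, he aborts.
\item Otherwise, in round $I$ he gives $*$ to $A$ and a fixed input to $B$. The answer of $A$ is the output.
\end{enumerate}
Bob may then publish the seed and all the outputs of the test rounds.

\begin{theorem}\label{thm:main}
For every $N$, Protocol~1 uses a seed of length
\[
k=\log T+(T-1)(3t+\log m)=O\!\left(\frac{\log(1/\epsilon)}{\epsilon^2}\Bigl(\ell+\log\frac1\epsilon\Bigr)\right)
\]
and has the following properties.
\begin{enumerate}
\item[(i)] Devices that fail each test with probability at most $3/m^2$, given the past, cause an abort with probability at most $\epsilon$. By~\eqref{eq:honest}, this includes the quantum devices of Section~\ref{sec:chain}.
\item[(ii)] Every attack has $\Delta_\ell\leq\epsilon$.
\item[(iii)] Every attack in which Eve's own system is quantum has $\Delta_N\leq\sqrt\epsilon$, even if the protocol is run with $\ell=0$.
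\end{enumerate}
\end{theorem}

\begin{proof}
(i) The number $X$ of failures satisfies $\E\,2^X\leq(1+3/m^2)^T\leq\exp(3F/8)$. Hence
\[
\Pr[X\geq F]\leq2^{-F}\exp(3F/8)\leq2^{-F/3}\leq\epsilon.
\]

(ii) A non-aborting value of $u$ consists of a seed $r$ and a history $h$ of $I-1$ tests that is consistent with $r$ and has fewer than $F$ failures. Write $\sum_u$ for the sum over these pairs. The probability of not aborting is
\begin{equation}\label{eq:mass}
\sum_u2^{-k}|v_h|\leq1.
\end{equation}

Now imagine that the same devices are given $T$ independent uniform tests, with no output round. Since $I$ is uniform and independent of the links,
\begin{equation}\label{eq:count}
\sum_u2^{-k}q_h=\frac1T\sum_{i=1}^T\Pr[\text{test $i$ fails and fewer than $F$ earlier tests fail}]\leq\frac FT=\frac8{m^2}.
\end{equation}
The inequality holds because at most $F$ of these $T$ events occur in any run.

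Let $\nabla_h$ be the value of $\nabla v$ after history $h$. Lemma~\ref{lem:chain} and~\eqref{eq:count} give
\[
\sum_u2^{-k}\nabla_h\leq16/m\leq\epsilon/5.
\]
Our choice of $t$ ensures that $\lambda\leq2^{-\ell/2}\epsilon\leq\frac12$. Applying Lemma~\ref{lem:exp}(a) for each $u$ and using~\eqref{eq:mass}, we obtain
\[
\Delta_\ell\leq\frac52\cdot\frac\epsilon5+\frac\epsilon2=\epsilon.
\]

(iii) Lemma~\ref{lem:exp}(b) and Cauchy--Schwarz give
\[
\Delta_N\leq\sum_u2^{-k}\sqrt{2|v_h|\nabla_h}\leq\sqrt{2\epsilon/5}.\qedhere
\]
\end{proof}

In particular, $O(\delta^{-4}\log^2(1/\delta))$ seed bits yield any desired number of bits with composable error $\delta$ against quantum side information.

\subsection*{Attacks on the seed}

Colbeck and Kent observed that the decision to abort can reveal part of the seed~\cite{CK}. This does no harm here, since the seed is not part of the output and our definition hands it to Eve.

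In fact, Eve may know the seed from the start, provided that it is independent of the devices. In this situation each seed $r$ has its own attack $(v^r_h)$, but the weights $|v^r_h|$ do not depend on $r$. The two lemmas apply separately to each $r$, and~\eqref{eq:mass} and~\eqref{eq:count} involve only weights. Theorem~\ref{thm:main} therefore holds unchanged. This is the input security property studied for quantum adversaries in~\cite{CY,CSW}.

\section{Limits on Other Protocols}

One might hope that other correlations, adaptive inputs or hashing would remove the dependence on $\ell$. The next theorem rules this out. It covers every protocol with finitely many rounds in which the inputs, the decision to abort and the output are functions of the seed and the preceding device outputs.

\begin{theorem}\label{thm:limits}
Consider a protocol with $D$ devices, $k\geq1$ seed bits and $N\geq1$ output bits. Suppose that some no-signalling devices pass it with probability at least $0.999$. Suppose also that, for some $\ell\leq N$, every attack has $\Delta_\ell\leq\epsilon\leq0.001$.
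\begin{enumerate}
\item[(a)] If $D=2$, then $\ell<201k+4$ and $\epsilon\geq1/(3300k)$.
\item[(b)] For any $D$, we have $\ell<k+4+200kD\,2^{(k+1)D+k}$.
\item[(c)] The bound in (b) also holds when honest and dishonest devices are isolated, provided that the inputs depend only on the seed.
\end{enumerate}
\end{theorem}

The proof is in the Appendix. For the bounds on $\ell$, Eve adds a little noise to the honest devices, too little for a short seed to detect reliably. The noise allows her to build, for each candidate value of the leaked bits, a measurement whose outcome is biased when that candidate is correct.

For fixed $\epsilon\leq0.001$ and $1\leq\ell\leq N$, the two theorems show that the optimal seed length with two devices is $\Theta(\ell)$, whatever the value of $N$. Taking $\ell=N$ shows that, in our model, fully composable expansion against no-signalling side information is at most linear with two devices. It is bounded for any fixed number of devices.

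\section{Discussion}

Two devices and a finite seed can certify any amount of randomness, and the certificate does not rely on quantum theory. Bob needs neither feedback nor hashing. Since signalling must be prevented only during a round, space-like separation is enough to keep the devices apart, and entanglement can be distributed as it is needed.

The protocol is a proof of principle. Honest devices must process $N$ qubits coherently, with a total error of order $\epsilon^2$ per round. This tolerance does not shrink with $N$, but meeting it for large $N$ would call for error correction inside the devices. The output length must also be chosen before the protocol starts.

Two questions remain. First, our bounds leave the dependence of the seed on the error between $1/\epsilon$ and roughly $1/\epsilon^2$. Second, Theorem~\ref{thm:limits} does not cover protocols that both are adaptive and keep their devices permanently isolated. We do not know whether such a protocol, with a fixed number of devices, can achieve unbounded expansion with $\Delta_N$ small against all no-signalling adversaries.

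\appendix
\section*{Appendix}

We prove Theorem~\ref{thm:limits}. The main tool is the approximate additivity of $f\log|f|$, familiar from the work of Ribe and of Kalton and Peck~\cite{Ribe,KP}. We apply a truncated version of it to a dual linear program.

Put $\eta=1/200$, and pad the protocol to a fixed number of rounds. Unless we are treating two devices explicitly, $x$ and $a$ denote the tuples of all inputs and outputs in a round. Let $H_h(a|x)$ be the honest behaviour after history $h$. If $h$ has probability zero, take any no-signalling behaviour.

Let $\omega(h)$ be the fraction of seeds that produce the inputs in $h$, given its outputs. When $\omega(h)>0$, let $\pi_h(x)$ be the fraction of these seeds that next produce $x$. Along any history with $\omega>0$,
\begin{equation}\label{eq:budget}
\sum_{\text{rounds}}\log\frac1{\pi_h(x)}\leq k,\qquad\text{and at most $2^k$ rounds have }\pi_h(x)<1.
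\end{equation}
After $h$, each device has at most $2^k$ possible inputs. We let $x$ range over the product of these sets, since a device can replace any other input by a possible one.

\subsection*{An almost additive function}

Let $\tau_0=2^{3-\ell}$, $\tau_1=2^{-k-1}$ and $L=\log(\tau_1/\tau_0)=\ell-k-4$. In proving the bounds on $\ell$ we may assume $L\geq1$. Define an odd function $\psi$ by
\[
\psi(f)=\frac1{L\ln2}\int_{\tau_0}^{\tau_1}(f-\tau)^+\,\frac{d\tau}\tau\qquad(f\geq0).
\]
It is non-decreasing and $1$-Lipschitz. It vanishes on $[-\tau_0,\tau_0]$, and $\psi(f)\geq f/2$ for $f\geq2^{-k}$.

\begin{lemma}\label{lem:add}
Let $\pi_i\geq0$ with $\sum_i\pi_i\leq1$, and put $\kappa_i=\min\{1,L^{-1}\log(1/\pi_i)\}$. For all real $f_i$,
\[
\Bigl|\psi\Bigl(\sum_if_i\Bigr)-\sum_i\psi(f_i)\Bigr|\leq\sum_i\kappa_i|f_i|.
\]
\end{lemma}

\begin{proof}
Both $\psi(z+f_i)-\psi(z)$ and $\psi(f_i)$ lie between $0$ and $f_i$. Terms with $\kappa_i=1$ can therefore be removed one at a time, each at cost $|f_i|$.

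Suppose the remaining $f_i$ are positive, with sum $f$. Then
\[
(f-\tau)^+-\sum_i(f_i-\tau)^+=\sum_i\min(f_i,\tau)-\min(f,\tau)\geq0.
\]
The integral of this against $d\tau/\tau$ over $(0,\infty)$ is $\sum_if_i\ln(f/f_i)$. By Gibbs' inequality it is at most $\sum_if_i\ln(1/\pi_i)$, which proves this case.

For mixed signs, let $f_\pm$ be the sums of $|f_i|$ over the positive and negative terms, and $\pi_\pm$ the sums of their weights. By oddness we may assume $f_+\geq f_-$. Apply the positive case to each group, with weights $\pi_i/\pi_\pm$. Apply it again to $f_+=(f_+-f_-)+f_-$, with weights $\pi_+$ and $\pi_-$. The three errors total at most $L^{-1}\sum_i|f_i|\log(1/\pi_i)$.
\end{proof}

\subsection*{A single round}

A \emph{response} $\xi$ specifies each device's output as a function of its own input. Call a function $c(x,a)$ \emph{balanced with value $c_0$} if $\sum_xc(x,\xi(x))=c_0$ for every response $\xi$.

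\begin{lemma}\label{lem:round}
Suppose that $D=2$ and $L\geq200k$, or that $L\geq200kD\,2^{(k+1)D+k}$. For each $h$ with $\omega(h)>0$ there are a behaviour $J_h$ and numbers $\delta_h(x)\in[0,1]$ with the following properties. The behaviour $P_h=(1-\delta_h)H_h+\delta_hJ_h$ is no-signalling. The $\delta_h(x)$ sum to at most $\eta$ along every history with $\omega>0$. Every balanced $c$ satisfies $\sum_{x,a}P_hc=c_0$ and
\begin{equation}\label{eq:local}
\sum_{x,a}(1-\delta_h)H_h\,\psi(c)\leq\psi(c_0)+20\sum_{x,a}\delta_hJ_h\,|c|.
\end{equation}
\end{lemma}

\begin{proof}
We omit the subscript $h$.

\emph{Two devices.} Set
\begin{equation}\label{eq:noise}
J(a,b|x,y)=H(a|x)H(b|y),\qquad\delta_{xy}=\min\Bigl\{1,\frac\eta k\log\frac1{\pi_{xy}}\Bigr\}.
\end{equation}
Then $P$ has the same marginals as $H$, so it is no-signalling. The bound on the sum of the $\delta$'s follows from~\eqref{eq:budget}. Since $L\geq k/\eta$, we also have $\kappa_{xy}\leq\delta_{xy}$.

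Varying a response at one input of each device shows that the mixed differences of $c_{xy}(a,b)$ vanish. Hence
\[
c_{xy}(a,b)=\bar c_{xy}+f_{xy}(a)+f'_{xy}(b),
\]
where $f_{xy}$ and $f'_{xy}$ have mean zero under the marginals of $H$. Varying a response at a single input then gives $\sum_yf_{xy}=0$ and $\sum_xf'_{xy}=0$. Thus $\sum_{x,y}\bar c_{xy}=c_0$, and so $\sum Pc=c_0$.

Put $n_{xy}=\E_J|c_{xy}|$. Then $|\bar c_{xy}|\leq n_{xy}$, while $\E|f_{xy}|$ and $\E|f'_{xy}|$ are at most $2n_{xy}$. In particular, $\E_H|c_{xy}|\leq5n_{xy}$.

Let $(x^*,y^*)$ be a most probable pair. Every other pair has $\pi_{xy}\leq\frac12$, and hence $\kappa_{xy}\geq1/L$. We apply Lemma~\ref{lem:add} to three groups of identities and take expectations under $H$.
\begin{enumerate}
\item For each pair other than $(x^*,y^*)$, use $c_{xy}=\bar c_{xy}+f_{xy}+f'_{xy}$ with weights $\frac13$. The error is at most $5n_{xy}(\log3)/L\leq8\kappa_{xy}n_{xy}$.
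\item With the weights $\pi_{xy}$, use
\[
c_{x^*y^*}=\bar c_{x^*y^*}-\sum_{y\neq y^*}f_{x^*y}-\sum_{x\neq x^*}f'_{xy^*},
\]
together with $\sum_yf_{xy}=0$ for $x\neq x^*$ and $\sum_xf'_{xy}=0$ for $y\neq y^*$. No summand occurs twice, so the total error is at most $5\sum\kappa_{xy}n_{xy}$.
\item With the same weights, use $c_0=\sum\bar c_{xy}$. The error is at most $\sum\kappa_{xy}n_{xy}$.
\end{enumerate}
On combining these, all terms $\E\psi(f_{xy})$ and $\E\psi(f'_{xy})$ cancel, because $\psi$ is odd and $H$ is no-signalling. We obtain
\[
\sum_{x,y}\E_H\psi(c_{xy})\leq\psi(c_0)+14\sum_{x,y}\delta_{xy}n_{xy}.
\]
Inserting the factors $1-\delta_{xy}$ costs at most $5\sum\delta_{xy}n_{xy}$. This proves~\eqref{eq:local}.

\emph{Any number of devices.} If only one input tuple is possible, a balanced $c$ is constant, and we take $\delta=0$. Otherwise take $\delta=\eta2^{-k}$ for all $x$. By~\eqref{eq:budget}, these sum to at most $\eta$.

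No-signalling behaviours are affine combinations of responses~\cite{AS}, and we need a bound on the coefficients. For one device with input set $X$, let $M_z$ be the following modification. Query the device on $z$ in advance, return the recorded output if the actual input is $z$, and otherwise return a fixed symbol. Let $M_\emptyset$ always return that symbol. Checking each input shows that
\begin{equation}\label{eq:id}
\mathrm{id}=\sum_{z\in X}M_z-(|X|-1)M_\emptyset
\end{equation}
on no-signalling behaviours. Once this is applied to every device, each term is a mixture of responses. Thus $H=\sum_\xi q_\xi\,\xi$, with $\sum q_\xi=1$ and $Q:=\sum|q_\xi|\leq2^{(k+1)D}$.

Take $J=Q^{-1}\sum|q_\xi|\,\xi$. Then $\sum Hc=\sum Jc=c_0$. Put $n_J=\sum_{x,a}J|c|$, so that $|c_0|\leq n_J$. Apply Lemma~\ref{lem:add}, with equal weights, to the at most $2^{kD}$ terms of $\sum_xc(x,\xi(x))=c_0$. Multiplying by $q_\xi$ and summing gives
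\[
\sum H\psi(c)\leq\psi(c_0)+\frac{kDQ}L\,n_J\leq\psi(c_0)+\delta n_J.
\]
Multiplication by $1-\delta$ now gives~\eqref{eq:local}, with $2$ in place of $20$.
\end{proof}

\subsection*{The bounds on $\ell$}

Suppose the bound on $\ell$ in (a) or (b) fails, so that Lemma~\ref{lem:round} applies.

\emph{The devices.} Form a tree rooted at the empty history. The children of an internal node $h$ are $(h,x,a)$ marked $H$ or $J$, with conditional weights $(1-\delta_h)H_h$ and $\delta_hJ_h$ respectively. A child is a leaf if it is marked $J$, has $\omega=0$, or completes the protocol. Beyond a leaf, the devices output fixed symbols. Let $p$ be the product of the conditional weights along a path.

Summing over the marks gives no-signalling devices. A mark $J$ occurs with probability at most $\eta$. With probability at least $0.999(1-\eta)\geq0.994$, none occurs and Bob accepts.

\emph{Eve's measurements.} A \emph{plan} chooses, at every internal node, a response and a mark for each $x$. Its indicator is the $0$--$1$ function on leaves that shows which leaves it can reach. Let $V$ be the span of the differences of these indicators.

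Suppose that for each $\sigma\in\{0,1\}^\ell$ we have $Z_\sigma\in V$ with $|Z_\sigma|\leq p$. Give Eve settings $\sigma$ and outcomes $e=\pm1$, with leaf weights $(p+eZ_\sigma)/2$. These weights are non-negative, and their sum over $e$ is $p$. After summing over marks they satisfy the no-signalling conditions, which are linear and hold for $p$ and for every plan. They therefore define an attack, in which $\E[e]=0$ for each fixed setting.

\emph{Choosing $Z_\sigma$.} On a complete leaf marked $H$, let $\phi_\sigma$ be the fraction of all seeds that are consistent with the leaf and make Bob accept with an output beginning with $\sigma$. On other leaves put $\phi_\sigma=0$. Each value of $\phi_\sigma$ is zero or at least $2^{-k}$, so $\psi(\phi_\sigma)\geq\phi_\sigma/2$.

Put $\mu_\sigma=\sum p\,\phi_\sigma$, and call $\sigma$ \emph{light} if $\mu_\sigma\leq2^{2-\ell}$. At most a quarter of all $\sigma$ are not light. By security, these have total probability at most $\frac14+\epsilon$. Hence
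\begin{equation}\label{eq:light}
\sum_{\sigma\ \text{light}}\mu_\sigma\geq0.74.
\end{equation}

Linear programming duality gives
\[
R_\sigma:=\max_{Z\in V,\ |Z|\leq p}\ \sum Z\phi_\sigma=\min_{c\perp V}\ \sum p\,|\phi_\sigma-c|.
\]
Let $Z_\sigma$ and $c$ be optimal. Since $c=0$ is feasible, $R_\sigma\leq\mu_\sigma$.

As $c\perp V$, its sum over the leaves of a plan is the same for all plans. Extend $c$ to an internal node by summing it over the leaves below that node, in any plan that reaches the node. This is well defined, because a plan can be changed below that node alone. Changing a single mark shows that $c(h,x,a)$ does not depend on the mark. Thus $c(h,\cdot,\cdot)$ is balanced with value $c(h)$.

By Lemma~\ref{lem:round}, $c(\emptyset)=\sum_{\text{leaves}}pc$, so $|c(\emptyset)|\leq\mu_\sigma+R_\sigma\leq2\mu_\sigma$. For light $\sigma$ this is at most $\tau_0$, and therefore $\psi(c(\emptyset))=0$. Multiply~\eqref{eq:local} by $p(h)$ and sum over internal nodes. The sum telescopes to
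\[
\sum_{H\text{-leaves}}p\,\psi(c)\leq20\sum_{J\text{-leaves}}p\,|c|.
\]
On the $H$-leaves, $\psi(c)\geq\phi_\sigma/2-|\phi_\sigma-c|$. On the $J$-leaves, $|c|=|\phi_\sigma-c|$. It follows that $R_\sigma\geq\mu_\sigma/40$ for light $\sigma$. For all other $\sigma$ we have $R_\sigma\geq0$.

\emph{Distinguishing.} Eve uses the first $\ell$ bits of the string as her setting. Consider the variable that equals $e$ if Bob accepts and $0$ otherwise.

In the real situation, the $H$-leaves contribute $\sum_\sigma R_\sigma$ to its mean, and the $J$-leaves contribute at least $-\eta$. In the ideal situation her setting is independent of the run. Since $\E[e]=0$, the mean is then at most the probability of aborting, which is at most $0.006$. By~\eqref{eq:light},
\[
2\Delta_\ell\geq\frac{0.74}{40}-0.005-0.006>0.002.
\]
This contradiction proves the bounds on $\ell$ in (a) and (b).

\emph{Isolated devices.} For (c), regard the whole protocol as one round. Each device has at most $2^k$ possible input strings, and responses are now required to be causal. Non-negative tables in the span of causal responses describe isolated devices. They extend to all input strings by having each device replace an impossible next symbol by a possible one.

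Only~\eqref{eq:id} needs to be changed. For a prefix $z$, let $M_z$ query the device on $z$ in advance, replay the outputs while the inputs follow $z$, and return fixed symbols afterwards. List the possible strings in lexicographic order as $z^1,\ldots,z^d$, and let $y^i$ be the longest common prefix of $z^i$ and $z^{i+1}$. Then
\[
\mathrm{id}=\sum_{i=1}^dM_{z^i}-\sum_{i=1}^{d-1}M_{y^i}.
\]
Indeed, on input $z^j$ the effect of $M_z$ depends only on the common prefix of $z$ and $z^j$. So $M_{z^i}$ cancels $M_{y^i}$ for $i<j$, and cancels $M_{y^{i-1}}$ for $i>j$. The coefficients again have total modulus below $2^{k+1}$, and the rest of the proof is unchanged.

\subsection*{The bound on $\epsilon$}

Let $D=2$, and let the devices use the behaviour $P_h$ defined by~\eqref{eq:noise} in every round. They pass with probability at least $0.994$. Let $Y=(-1)^{s_1}$ if Bob accepts, where $s_1$ is the first output bit, and let $Y=0$ otherwise. Put $\vartheta=\eta/(8k)$. Eve will have one setting for each seed $r$.

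Fix $r$ and a history $h$ consistent with it, and let $(x_0,y_0)$ be the next inputs. Let $d(a,b)$ be the change in $\E[Y\,|\,r,\text{history}]$ caused by the next outputs. It has mean zero, and $|d|\leq2$. We extend $\vartheta dP_h$ from the pair $(x_0,y_0)$ to a signed no-signalling table $Z$ of total weight zero, with marginals $\alpha_x(a)H_h(a|x)$ and $\beta_y(b)H_h(b|y)$.

Set $\alpha_{x_0}=\vartheta\,\E[d|a]$ and $\beta_{y_0}=\vartheta\,\E[d|b]$. If the most probable pair $(x^*,y^*)$ differs from $(x_0,y_0)$, treat it as follows.
\begin{itemize}
\item If $x^*=x_0$, put $Z=\alpha_{x_0}P_h$ on that pair, and let $\beta_{y^*}=\E[\alpha_{x_0}|b]$, computed on that pair.
\item If $y^*=y_0$, proceed symmetrically.
\item Otherwise, put $Z=0$ on that pair.
\end{itemize}
Set all the remaining $\alpha_x$ and $\beta_y$ to zero. On every remaining pair, put $Z=(\alpha_x+\beta_y)J_h$. These pairs have $\delta_{xy}\geq\eta/k$, so $|Z|\leq4\vartheta J_h\leq P_h/2$. Thus $Z$ has the required marginals, and $|Z|\leq P_h/2$ everywhere.

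Define $\zeta_r(\emptyset)=0$. In a round that follows a history consistent with $r$, add $Z/P_h$ to $\zeta_r$, reading $0/0$ as $0$. In other rounds leave $\zeta_r$ unchanged. On consistent histories,
\[
\zeta_r(h)=\vartheta\bigl(\E[Y|r,h]-\E[Y|r]\bigr),
\]
so $|\zeta_r|\leq2\vartheta+\frac12\leq1$ everywhere. If $p(h)$ is the weight of $h$ for these devices, then
\[
v_h(e|r)=p(h)\,\frac{1+e\,\zeta_r(h)}2,\qquad e=\pm1,
\]
satisfies~\eqref{eq:ns} and is an attack.

Eve uses the published seed as her setting. The mean of $eY$ is zero in the ideal situation, and $\vartheta\,\E_r\mathrm{Var}(Y|r)$ in the real one. Security also gives $\E_r\bigl|\E[Y|r]\bigr|\leq2\epsilon$. Therefore
\[
2\epsilon\geq2\Delta_0\geq\vartheta\,(0.994-2\epsilon)\geq\frac{0.992}{1600k},
\]
and so $\epsilon\geq1/(3300k)$. This completes the proof of Theorem~\ref{thm:limits}.

\end{document}
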